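\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true,allcolors=black]{hyperref}
\numberwithin{equation}{section}
\declaretheorem[name=Theorem]{thm}
\declaretheorem[name=Proposition]{prop}
\declaretheorem[name=Lemma]{lemma}
\newtheorem*{thm*}{Theorem}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\D{\mathbb D}
\def\o{\omega}\def\l{\lambda}\def\ve{\varepsilon}
\def\bo{\bm\omega}\def\bl{{\bm\lambda}}\def\bxi{\bm\xi}
\def\ba{\bm a}\def\bb{{\bm b}}\def\be{\bm e}\def\bk{{\bm k}}
\def\bu{\bm u}\def\bv{\bm v}\def\bx{{\bm x}}\def\by{\bm y}
\def\cC{\mathcal C}\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cQ{\mathcal Q}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\Res{\operatorname*{Res}}\def\dist{\operatorname{dist}}

\begin{document}
\begin{center}
{\bf\large Ruijsenaars wave functions and $S$-duality\\[4pt] of Nekrasov partition functions}
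\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the integral transform whose kernel is the wave function of the $n$-particle Ruijsenaars hyperbolic system acts on the Nekrasov partition function of the $\mathcal N=2^*$ theory with gauge group $U(n)$ as the modular transformation $\tau\to-1/\tau$. The result holds for every $n$, with complex periods and coupling constant. It implies $S$-duality of the $SU(n)$ partition function on the squashed four-sphere, with all instanton contributions included. The proof combines the difference equations and the coupling reflection symmetry of the wave function with the argument behind Hardy's uncertainty principle.
\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Ruijsenaars system and wave function}
Fix two periods $\bo=(\o_1,\o_2)$ and a coupling constant $g$, and put
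\begin{equation}
Q=\o_1+\o_2,\qquad g^*=Q-g,\qquad \kappa=\frac{gg^*}{\o_1\o_2},\qquad \hat c=\frac{c}{\o_1\o_2}\quad(c\in\C).
\end{equation}
We call the parameters \emph{admissible} if
\begin{equation}\label{adm}
\Re\o_1>0,\quad \Re\o_2>0,\qquad 0<\Re g<\Re Q,\qquad 0<\Re\hat g<\Re\hat Q .
\end{equation}
The substitution $(g,\bo)\to(\hat g^*,\hat\bo)$ is an involution that preserves \eqref{adm} and $\kappa$. A hat over a function, an operator or a set means that this substitution has been made in it.

For tuples $\bx=(x_1,\dots,x_n)$ we write $x_{ij}=x_i-x_j$, $\underline\bx=\sum x_i$, $(\bx,\by)=\sum x_iy_i$ and $\bx^2=(\bx,\bx)$. The Euclidean norm is $|\bx|$, and $\be_I$ is the indicator vector of a subset $I\subset[n]=\{1,\dots,n\}$. In the variables $\ba=\imath\bx$ the Hamiltonians of the Ruijsenaars hyperbolic system \cite{R1} are conjugate to the Macdonald operators
\begin{equation}\label{M}
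(M_rf)(\ba)=\sum_{|I|=r}A_I(\ba)\,f(\ba+\o_1\be_I),\qquad r=1,\dots,n,
\end{equation}
where
\begin{equation}
A_I(\ba)=\prod_{i\in I,\ j\notin I}A(a_{ij}),\qquad A(z)=\frac{\sin\frac{\pi}{\o_2}(z+g)}{\sin\frac{\pi}{\o_2}z}.
\end{equation}
Let $\Gamma_2$ and $S_2$ be the double gamma and double sine functions with periods $\bo$, see Appendix~\ref{AppA}. Set
\begin{equation}
m(z)=\frac{S_2(z)}{S_2(z+g)},\qquad \mu(\bx)=\prod_{i\ne j}m(\imath x_{ij}),\qquad K(x)=\frac1{m(\imath x+g^*/2)} .
\end{equation}
The wave function of M.~Halln\"as and S.~Ruijsenaars \cite{HR1} equals $e^{2\pi\imath\l_1x_1}$ for $n=1$. For $n>1$ it is defined by
\begin{equation}\label{Psi}
\Psi_\bl(\bx)=\frac{c_0^{1-n}}{(n-1)!}\int_{\R^{n-1}}d\by\;e^{2\pi\imath\l_n(\underline\bx-\underline\by)}\prod_{i=1}^n\prod_{j=1}^{n-1}K(x_i-y_j)\;\mu(\by)\,\Psi_{\bl'}(\by),
\end{equation}
where $\bl'=(\l_1,\dots,\l_{n-1})$ and $c_0=\sqrt{\o_1\o_2}\,S_2(g)$. Evidently $\Psi_\bl(-\bx)=\Psi_{-\bl}(\bx)$.

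We use three deeper properties of this function. For admissible parameters they were proved by N.~Belousov, S.~Derkachov, S.~Kharchev and S.~Khoroshkin. The first is the eigenvalue equation (\cite{HR1} for real periods, \cite[Theorem 1]{BDKK2} in general): if $\Re g<\Re\o_2$, then
\begin{equation}\label{eig}
M_r\,\Psi_\bl(-\imath\ba)=e_r\bigl(e^{2\pi\o_1\bl}\bigr)\,\Psi_\bl(-\imath\ba).
\end{equation}
Here $e_r$ is the elementary symmetric polynomial and the exponential is taken componentwise. The second is the duality \cite[Theorem 5]{BDKK2}
\begin{equation}\label{dual}
\Psi_\bl(\bx)=\hat\Psi_\bx(\bl),
\end{equation}
which shows that $\Psi$ is symmetric in $\bl$ as well as in $\bx$. The third is the reflection symmetry \cite[Theorem 5]{BDKK4}
\begin{equation}\label{refl}
\Psi_\bl(\bx;g^*)=\eta(\bx)\,\hat\eta(\bl)\,\Psi_\bl(\bx;g),\qquad \eta(\bx)=\prod_{i\ne j}S_2^{-1}(\imath x_{ij}+g).
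\end{equation}

Integration against $\mu(\bx)\Psi_\bl(\bx)$ generalizes the Fourier transform and is unitary for real parameters \cite{BDKK3,BK}. The subject of this paper is the function that plays the role of the Gaussian for this transform.

\subsection{Nekrasov function}
For a Young diagram $Y$ let $Y_p$ and $\tilde Y_s$ be the lengths of its $p$-th row and $s$-th column. Given diagrams $Y^1,\dots,Y^n$ and a box $(p,s)\in Y^i$, put
\begin{equation}
E_{ij}(p,s)=a_j-a_i+(p-\tilde Y^j_s)\,\o_1+(Y^i_p-s+1)\,\o_2 .
\end{equation}
The instanton partition function \cite{N} of the $U(n)$ theory with one adjoint hypermultiplet is $Z(\ba|q)=\sum_{k\ge0}Z_k(\ba)q^k$, where
\begin{equation}\label{Zk}
Z_k(\ba)=\sum_{|Y^1|+\ldots+|Y^n|=k}\ \prod_{i,j=1}^n\ \prod_{\square\in Y^i}\frac{(E_{ij}(\square)-g)(E_{ij}(\square)-g^*)}{E_{ij}(\square)\,(E_{ij}(\square)-Q)} .
\end{equation}
The periods are the equivariant parameters, and $g$ is the mass. For $n=1$ the series equals $\prod_{k\ge1}(1-q^k)^{\kappa-1}$, see \cite{CO}. We divide by $n$ copies of this product:
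\begin{equation}
H(\ba|q)=Z(\ba|q)\prod_{k\ge1}(1-q^k)^{n(1-\kappa)} .
\end{equation}
For non-real $\o_1/\o_2$ and generic parameters, convergence of $Z$ in the unit disc is a theorem of B.~Le~Floch \cite{LF}. We need an auxiliary version that is uniform in $\Im\ba$ and allows real periods. It is proved in Section~\ref{sec:bounds}.

\begin{restatable}{prop}{Conv}\label{conv}
Let $\Re\o_1,\Re\o_2>0$, $g\in\C$ and $|q|<1$. In the tube $\max|\Re a_{ij}|<\Re Q$ the series $\sum Z_k(\ba)q^k$ converges to a function holomorphic in $\ba,\bo,g,q$. This function is bounded uniformly in $\Im\ba$ and locally uniformly in the remaining variables.
\end{restatable}

The full Nekrasov function also contains the classical and one-loop factors. With $q=e^{2\pi\imath\tau}$ it reads
\begin{equation}\label{F}
F(\ba|\tau)=e^{-\imath\pi\hat\tau\ba^2}\,W(\ba)\,H(\ba|q),\qquad
W(\ba)=\prod_{i\ne j}\frac{\Gamma_2(g^*+a_{ij})}{\Gamma_2(Q+a_{ij})} .
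\end{equation}

\subsection{Modular transformation}
Our main result is the following.

\begin{restatable}{thm}{Main}\label{main}
Let $n\ge1$, let $g,\bo$ be admissible, and let $\Im\tau>0$, $\Im\hat\tau>0$. Put $w=\frac n2+\frac{n(n-1)}2\kappa$. Then for $\max|\Im\l_{ij}|<\Re\hat g$
\begin{equation}\label{S}
\frac1{n!}\int_{\R^n}d\bx\;\mu(\bx)\,\Psi_\bl(\bx)\,F(\imath\bx|\tau)=(-\imath\hat\tau)^{-w}\,\hat F\Bigl(\imath\bl\,\Big|-\frac1\tau\Bigr).
\end{equation}
The integral converges absolutely, and the power is the principal one.
\end{restatable}

For $n=1$ this is the Fourier transform of a Gaussian. In the customary normalization $\bo=(b,b^{-1})$ the assumptions reduce to $\Re b>0$, $0<\Re g<\Re Q$ and $\Im\tau>0$, and $\hat F$ is just $F$ with $g$ replaced by $g^*$. Thus every ratio $\o_1/\o_2$ outside $(-\infty,0]$ is covered.

Theorem~\ref{main} has a consequence in which the wave function no longer appears. Let $\o_1\o_2=1$ and $\Upsilon(z)=\Gamma_2^{-1}(z)\Gamma_2^{-1}(Q-z)$. Consider
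\begin{equation}\label{sphere}
\mathcal Z(\tau)=\int_{\underline\bx=0}d\bx\;e^{-2\pi\Im\tau\,\bx^2}\prod_{i\ne j}\frac{\Upsilon(\imath x_{ij})}{\Upsilon(g+\imath x_{ij})}\;H(\imath\bx|q)\,H(-\imath\bx|\bar q),
\end{equation}
where $\bx$ is real. For positive periods and real $\kappa$ the last two factors equal $|H(\imath\bx|q)|^2$. Up to an explicit prefactor, \eqref{sphere} is the integral obtained by V.~Pestun \cite{P} and by N.~Hama and K.~Hosomichi \cite{HH} as the partition function of the $\mathcal N=2^*$ $SU(n)$ theory on the round and the squashed four-sphere. Electric-magnetic duality \cite{MO} predicts that it is modular.

\begin{restatable}{thm}{Sphere}\label{sph}
For all $n\ge2$ and all admissible $g,\bo$ with $\o_1\o_2=1$, the function
\begin{equation*}
(\Im\tau)^{\frac{(n-1)(1+n\kappa)}2}\,\mathcal Z(\tau)
\end{equation*}
on the upper half-plane is invariant under $SL_2(\Z)$.
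\end{restatable}

Both theorems are proved in Section~\ref{sec:mod}. Under the AGT correspondence \cite{AGT,W}, which we do not use, $F$ is up to explicit factors the $W_n$ conformal block on a torus with one semi-degenerate insertion. Theorem~\ref{main} then gives the modular kernel of these blocks, and Theorem~\ref{sph} is the torus bootstrap equation of Toda theory for such an insertion.

An identity of the form \eqref{S} has been expected on physical grounds. The modular kernel should be the partition function of the three-dimensional theory on a duality wall \cite{DGG,HLP}; see \cite[Appendix B]{BFHR} for general $n$. That partition function is the integral \eqref{Psi}, see \cite{BKK}. Modular properties of the instanton sum have also been tested in the expansion in the mass \cite{BFFLM}. For $n=2$ formula \eqref{S} is the transformation of the Virasoro one-point block with the kernel found by J.~Teschner \cite{T}. Rigorous results on transformations of Virasoro blocks come from probabilistic Liouville theory, see \cite{BGKRX} and the work of Ghosal, Remy, Sun and Sun quoted there. The case of central charge $1$, which is outside our range, is treated in \cite{DDG}. We know of no earlier proof of either theorem for any $n\ge3$.

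\subsection{Scheme of the proof}
The two sides of \eqref{S} are given by series at different cusps, so they cannot be compared term by term. We compare them as functions of $\bl\in\C^n$, in three steps.

First, both sides are \emph{quasi-invariant}: they take equal values at certain pairs of points. For the right-hand side this is the residue formula of E.~Sysoeva and A.~Bykov \cite{SB}. For the left-hand side we deduce it from the difference equations. For $n=2$ N.~Nemkov \cite{Ne} observed that the kernel and the block obey the same residue relations. Similar conditions define the Baker--Akhiezer functions of Macdonald operators \cite{C,CE}.

Second, we expand the normalized difference of the two sides in powers of $g-\o_2$. All the residues vanish at $g=\o_2$. Hence the first non-zero coefficient of the expansion, if there is one, is an entire function.

Third, we estimate this function in three ways. One of the estimates uses \eqref{refl} to pass from $g\approx\o_2$ to $g\approx\o_1$. The Phragm\'en--Lindel\"of argument of G.~H.~Hardy \cite{H} then shows that the function is zero.

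From now on $n\ge2$. The letters $C,c,N$ denote positive constants that may change from line to line.

\section{Nekrasov function}
\subsection{Bounds}\label{sec:bounds}
Let $\Re\o_i>0$ and $\o_1/\o_2\notin\R$, so that $\cL=\Z\o_1+\Z\o_2$ is a lattice. Let $\ell$ be the smallest among $1$, $\Re\o_1$, $\Re\o_2$ and the lengths of the non-zero vectors of $\cL$. Put
\begin{equation}
\delta=\delta(\bo)=\frac{\ell}{4n^3},\qquad \Omega=\{\ba\in\C^n\colon \dist(a_{ij},\cL)\ge\delta\ \text{ for all } i\ne j\}.
\end{equation}
The set $\Omega$ is invariant under permutations and under shifts by $\cL^n$. The next lemma and the maximum principle let us extend bounds on holomorphic functions from $\Omega$ to other points. Lemmas \ref{disc} and \ref{Zbound} remain true if $\ell$ is replaced by a smaller positive number.

\begin{lemma}\label{disc}
Every $\ba\in\C^n$ is the centre of a closed disc, lying in a complex line, whose boundary is contained in $\Omega$. On this disc the coordinates and their differences deviate from those of $\ba$ by at most $\ell/4$.
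\end{lemma}
\begin{proof}
Consider the circles $\ba+\zeta\,(1,2,\dots,n)$, $|\zeta|=\rho$, with $0<\rho\le\ell/4n$. For a pair $i<j$ at most one lattice point is closer than $\ell/2$ to $a_{ij}$, and only this point can violate the condition defining $\Omega$. It excludes an interval of radii of length at most $2\delta$. Since $n(n-1)\delta<\ell/4n$, some radius remains.
\end{proof}

\begin{lemma}\label{Zbound}
For $\ba\in\Omega$ and $k\ge1$ we have $\log|Z_k(\ba)|\le C\delta^{-1/3}k^{24/25}$. The constant depends only on $n$ and on upper bounds for $|g|$ and $|Q|$.
\end{lemma}
\begin{proof}
Each factor in \eqref{Zk} equals $1+gg^*/(E(E-Q))$. On $\Omega$ we have $|E|,|E-Q|\ge\delta$; for $i=j$ both numbers are non-zero lattice vectors. Hence the logarithm of the modulus of a factor is at most $C\log(1/\delta)$. It is also at most $C\delta^{-1}|E|^{-2}$.

Fix $i,j$. The value of $E_{ij}(p,s)$ determines $p-\tilde Y^j_s$ and $Y^i_p-s$. If two boxes with the same value lie in rows of equal length, then they have the same $s$, and therefore the same $p$. So boxes with a given value lie in rows of distinct lengths, and there are at most $\sqrt{2k}$ of them.

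Distinct values of $E_{ij}$ are at distance at least $\delta$ from each other and from $0$. By comparing areas, the $l$-th smallest of them has $|E|^2\ge l\delta^2/9$. Thus $\sum_\square|E_{ij}(\square)|^{-2}\le C\delta^{-2}\sqrt k\log2k$. The sum \eqref{Zk} has at most $e^{C\sqrt k}$ terms, so
\begin{equation*}
\log|Z_k(\ba)|\le C\min\bigl(\delta^{-3}\sqrt k\,\log 2k,\ k\log(1/\delta)\bigr).
\end{equation*}
It remains to bound the minimum by the geometric mean with weights $1/10$ and $9/10$.
\end{proof}

\Conv*
\begin{proof}
We first recall why $Z_k$ is holomorphic in the tube, although separate terms of \eqref{Zk} are not. The sum \eqref{Zk} is the fixed point formula for the equivariant integral of a polynomial characteristic class over the moduli space of framed sheaves of rank $n$ with $c_2=k$, see \cite[Section 2]{NY}. Finitely many of the invariants $\operatorname{tr}(B_{\alpha_1}\cdots B_{\alpha_l})$ and $(JB_{\alpha_1}\cdots B_{\alpha_l}I)_{ij}$ of the ADHM data give a proper equivariant map from this space to a vector space. Pushing the class forward, we see that $Z_k$ is a polynomial divided by the product of the weights of these invariants. Up to sign, the weights are $p\o_1+s\o_2$ with $p,s\ge0$, $p+s>0$, and $a_{ij}+p\o_1+s\o_2$ with $p,s\ge1$. None of them vanishes in the tube.

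Fix $\ve>0$ and let $\bo$ vary in a small neighbourhood of a given point. Consider those $\ba$ for which $\max|\Re a_{ij}|\le\Re Q-\ve$ throughout this neighbourhood. For non-real $\o_1/\o_2$ apply Lemmas \ref{disc} and \ref{Zbound} with $\ell$ replaced by $\min(\ell,\ve)$. The discs stay in the tube, and $\delta\ge c\,|\Im(\o_1/\o_2)|$. Therefore
\begin{equation*}
\log|Z_k(\ba)|\le C\,|\Im(\o_1/\o_2)|^{-1/3}k^{24/25}.
\end{equation*}
The left-hand side is subharmonic in $\o_1$. Average it over a circle $\o_1+\rho\,\o_2e^{\imath\theta}$ with a small fixed $\rho$. The integral $\int_0^{2\pi}|y+\rho\sin\theta|^{-1/3}d\theta$ is bounded uniformly in $y\in\R$. Hence $|Z_k(\ba)|\le\exp(Ck^{24/25})$ on a smaller neighbourhood, real ratios included. All the assertions follow.
\end{proof}

When all $|a_{ij}|$ tend to infinity, the factors of \eqref{Zk} with $i\ne j$ tend to $1$. So for non-real $\o_1/\o_2$ dominated convergence gives, locally uniformly in $g$,
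\begin{equation}\label{Hlim}
|H(\ba|q)|\le C,\qquad H(\ba|q)\to1\ \text{ as }\ \min_{i\ne j}|a_{ij}|\to\infty,\qquad \ba\in\Omega\cup\imath\R^n .
\end{equation}

\subsection{Quasi-invariant functions}
In the rest of this section $\o_1/\o_2\notin\R$ and $g\notin\cL$. Put
\begin{equation}
\Pi_z(\ba)=\prod_{i\ne j}\Gamma_2(Q-z+a_{ij}),\qquad \Pi=\Pi_g,
\end{equation}
so that $W=\Pi/\Pi_0$. For $p,s\in\Z$ introduce the hyperplane and the reflection
\begin{equation*}
\cH_{p,s}=\{a_{12}=p\o_1+s\o_2\},\qquad \sigma_s\ba=(a_2+s\o_2,\ a_1-s\o_2,\ a_3,\dots,a_n).
\end{equation*}
The map $\sigma_s$ fixes $\cH_{0,s}$ pointwise and exchanges $\cH_{p,s}$ with $\cH_{-p,s}$. The function $\Pi$ is finite and non-zero at generic points of all these hyperplanes.

We call a symmetric function $\Phi$ \emph{quasi-invariant}, and write $\Phi\in\cQ$, if $\Phi/\Pi$ is entire and
\begin{equation}\label{qi}
\Phi=\Phi\circ\sigma_s\quad\text{on }\cH_{p,s}\qquad\text{for all }p,s\in\Z.
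\end{equation}
It suffices to require this for $p,s\ge1$. Indeed, the condition is automatic if $ps=0$, and $\sigma_s$ and the transposition $(12)$ turn it into the conditions for $(-p,s)$ and $(-p,-s)$.

For $p,s\ge1$ and $\ba\in\cH_{p,s}$, formula \eqref{rect} shows that the ratio $\Pi_z(\sigma_s\ba)/\Pi_z(\ba)$ is the polynomial
\begin{multline}\label{P}
P_{p,s}(\ba;z)=\prod_{i=-p}^{p-1}\prod_{j=-s}^{s-1}(z+i\o_1+j\o_2)\\
\times\prod_{l=3}^n\prod_{i=1}^p\prod_{j=1}^s(a_{2l}+i\o_1+j\o_2-z)(a_{l1}+i\o_1+j\o_2-z).
\end{multline}
In terms of the entire function $f=\Phi/\Pi$, condition \eqref{qi} thus reads
\begin{equation}\label{qif}
f(\ba)=P_{p,s}(\ba;g)\,f(\sigma_s\ba),\qquad \ba\in\cH_{p,s},\quad p,s\ge1 .
\end{equation}
By \eqref{G1}, the Macdonald operators act on $f$ as follows:
\begin{equation}\label{gauge}
\begin{gathered}
\Pi^{-1}M_r(\Pi f)(\ba)=\sum_{|I|=r}\ \prod_{i\in I,\ j\notin I}B(a_{ij})\;f(\ba+\o_1\be_I),\\
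B(z)=\frac1{2\sin\frac{\pi z}{\o_2}\;\Gamma_1(z+g)\,\Gamma_1(z+g^*)} .
\end{gathered}
\end{equation}
Here $1/\Gamma_1$ is entire and has no zeros in the open right half-plane.

\begin{lemma}\label{Qlem}
{\rm(i)} The operators $M_1,\dots,M_n$ and $M_n^{-1}$ preserve $\cQ$.

{\rm(ii)} If $\Phi$ is a symmetric eigenfunction of $M_1$ and $\Phi/\Pi$ is entire, then $\Phi\in\cQ$.
\end{lemma}
\begin{proof}
The function $A$ is $\o_2$-periodic, so $M_r$ commutes with $\sigma_s$. In both parts put $U=\Phi-\Phi\circ\sigma_s$.

(i) The operators $M_n^{\pm1}$ are simultaneous translations, and for them the claim is clear. By \eqref{gauge}, $M_r\Phi/\Pi$ has at most simple poles, which lie on the hyperplanes $a_{ij}\in\Z\o_2$. The terms of \eqref{M} that are singular on $\cH_{0,s}$ come in pairs $I=I'\cup\{1\}$ and $I=I'\cup\{2\}$. In each pair the coefficients have opposite residues. The two values of $\Phi$ agree by \eqref{qi} with $p=1$. Hence $M_r\Phi/\Pi$ is entire.

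Further, $M_r\Phi-(M_r\Phi)\circ\sigma_s=M_rU$. This vanishes on $\cH_{p,s}$ for $p\ne0$, since the coefficients are generically finite there and $U$ vanishes on $\cH_{p,s}$ and $\cH_{p\pm1,s}$.

(ii) The function $U$ satisfies the same equation as $\Phi$. It is regular at generic points of every $\cH_{p,s}$. It is odd under $\sigma_s$, so it vanishes on $\cH_{0,s}$. Taking the residue of the equation on $\cH_{0,s}$ gives
\begin{equation*}
0=U(\ba+\o_1\be_{\{1\}})-U(\ba+\o_1\be_{\{2\}})=2U(\ba+\o_1\be_{\{1\}}),\qquad \ba\in\cH_{0,s},
\end{equation*}
because $\sin(\pi g/\o_2)\ne0$. Thus $U$ vanishes on $\cH_{1,s}$. For $p\ge1$ the coefficients are generically finite and non-zero on $\cH_{p,s}$. There the equation expresses the values of $U$ on $\cH_{p+1,s}$ through its values on $\cH_{p,s}$ and $\cH_{p-1,s}$. Induction on $p$ finishes the proof.
\end{proof}

\subsection{Residue formula}
We quote the following result from \cite[formulas (3.2), (3.3), (3.5)]{SB}. The parameters there are $\epsilon_i=\o_i$ and $M=-g$.

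\begin{thm*}[Sysoeva--Bykov]
As a function of $\ba$, the coefficient $Z_k$ has only simple poles. They lie on the hyperplanes $a_{ij}=p\o_1+s\o_2$ with $i\neq j$ and $p,s\ge1$. With the convention $Z_k=0$ for $k<0$,
\begin{equation}\label{res}
\Res_{a_{12}=p\o_1+s\o_2}Z_k(\ba)=\frac{P_{p,s}(\ba;g)}{\partial_zP_{p,s}(\ba;0)}\;Z_{k-ps}(\sigma_s\ba).
\end{equation}
\end{thm*}

The next statement is the form that \cite[(3.17)]{SB} takes with our one-loop factor.

\begin{prop}\label{FQ}
The function $F(\ba|\tau)/\Pi(\ba)$ is entire in $(\ba,g)$, and $F\in\cQ$ for $g\notin\cL$.
\end{prop}
\begin{proof}
The zeros of $1/\Pi_0$ cancel the poles of $Z_k$, so $f_k=Z_k/\Pi_0$ is entire. By Lemmas \ref{disc} and \ref{Zbound} the series $\sum f_kq^k$ converges locally uniformly.

Near a generic point of $\cH_{p,s}$ and near $z=0$, the only singular factor of $\Pi_z(\ba)$ is $\Gamma_2(Q-z-a_{12})$. It depends on $z$ and $a_{12}$ only through their sum. Hence $\Pi_0(\sigma_s\ba)/\Pi_0(\ba)$ vanishes on $\cH_{p,s}$, and its derivative in $a_{12}$ there is $\partial_zP_{p,s}(\ba;0)$. So \eqref{res} becomes $f_k(\ba)=P_{p,s}(\ba;g)f_{k-ps}(\sigma_s\ba)$.

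Summation over $k$ produces an extra factor $q^{ps}$. The Gaussian in \eqref{F} cancels it, since $\ba^2-(\sigma_s\ba)^2=2ps\,\o_1\o_2$ on $\cH_{p,s}$. This gives \eqref{qif}.
\end{proof}

\section{Wave function}
For real vectors we use the notation
\begin{equation*}
\langle\bx\rangle=\sum_{i<j}|x_{ij}|,\qquad d(\bx)=\min_i\,(x_i-x_{i+1}),\qquad h(\bv,\bx)=\max_{\sigma\in S_n}(\sigma\bv,\bx),
\end{equation*}
and $\cC$ denotes the chamber $x_1\ge\dots\ge x_n$. We pass to the spectral variable $\bb=\imath\bl$ and set
\begin{equation}
\psi(\bb,\bx)=e^{\pi\hat g\langle\bx\rangle}\,\Psi_{-\imath\bb}(\bx),\qquad \bx\in\R^n,\qquad \bv=\Re\bb .
\end{equation}

\subsection{Estimates in a tube}
The following lemma is a variant of the bounds in \cite{BDKK2} and the asymptotics in \cite{HR3}. What matters here is uniformity in $\Im\bb$.

\begin{lemma}\label{tube}
Let the parameters be admissible and $\max|v_{ij}|<\Re\hat g$. Then $\psi$ is holomorphic in $\bb,g,\bo$, and
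\begin{equation}\label{tube1}
|\psi(\bb,\bx)|\le C(1+|\bx|)^Ne^{2\pi h(\bv,\bx)} .
\end{equation}
If in addition $d(\bv)>0$ and $\bx\in\cC$, then
\begin{equation}\label{tube2}
\Bigl|e^{-2\pi(\bb,\bx)}\psi(\bb,\bx)-\prod_{i<j}\hat m(b_{ij})^{-1}\Bigr|\le C(1+|\bx|)^Ne^{-c\,d(\bx)} .
\end{equation}
The constants depend only on $n,g,\bo$ and the differences $v_{ij}$, and can be chosen locally uniformly in them.
\end{lemma}
\begin{proof}
We use induction on $n$, starting from the plane wave. Adding a number $z$ to all $b_j$ multiplies $\psi$ by $e^{2\pi z\underline\bx}$, so we may assume $b_n=0$. We may also assume $\bx\in\cC$. By \eqref{mas}, the functions
\begin{equation*}
K_0(u)=K(u)e^{\pi\hat g|u|},\qquad \mu_0(u)=m(\imath u)m(-\imath u)e^{-2\pi\hat g|u|}
\end{equation*}
equal $1+O(e^{-c|u|})$ on $\R$. The recursion \eqref{Psi} takes the form
\begin{equation*}
\psi(\bb,\bx)=c_0^{1-n}\int_{y_1\ge\dots\ge y_{n-1}}d\by\;e^{\pi\hat gL(\bx,\by)}\prod_{i,j}K_0(x_i-y_j)\prod_{i<j}\mu_0(y_{ij})\;\psi(\bb',\by),
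\end{equation*}
where $L(\bx,\by)=\langle\bx\rangle+\langle\by\rangle-\sum_{i,j}|x_i-y_j|$.

Let $y_j^*$ be the point of $[x_{j+1},x_j]$ nearest to $y_j$, and let $\Delta=\sum|y_j-y_j^*|$. Lemma~\ref{inter} gives
\begin{equation*}
L\le-2\Delta,\qquad h(\bv',\by)\le h(\bv',\by^*)+\Delta\max|v_j|\le h(\bv,\bx)+\Delta\max|v_j| .
\end{equation*}
Since $\max|v_j|<\Re\hat g$, the integrand is at most $C(1+|\by|)^Ne^{2\pi h(\bv,\bx)-c\Delta}$. This proves \eqref{tube1} and holomorphy.

Now let $d(\bv)>0$, so that $0<v_j<\Re\hat g$ for $j<n$. Put $u_j=y_j-x_j$ and $u^+=\max(u,0)$. Then $\Delta\ge\sum u_j^+$. After division by $e^{2\pi(\bb,\bx)}$ the integrand is bounded by
\begin{equation*}
C(1+|\by|)^N\prod_je^{2\pi(v_ju_j-\Re\hat g\,u_j^+)}\le C(1+|\by|)^Ne^{-c|\bu|}.
\end{equation*}
Up to the error allowed in \eqref{tube2}, we may therefore integrate over the cube $|u_j|\le d(\bx)/4$ only.

On this cube $d(\by)\ge d(\bx)/2$ and $L=-2\sum u_j^+$. The factors $\mu_0(y_{ij})$ and $K_0(x_i-y_j)$ with $i\ne j$ are $1+O(e^{-c\,d(\bx)})$. Replace them by $1$, apply the induction hypothesis to $\psi(\bb',\by)$, and extend the integration back to $\R^{n-1}$. The result is $\prod_{i<j<n}\hat m(b_{ij})^{-1}$ times the product over $j<n$ of
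\begin{equation*}
c_0^{-1}\int_\R du\;K(u)\,e^{(2\pi b_j-\pi\hat g)u}=\hat m(b_j)^{-1},
\end{equation*}
see \eqref{four}. These integrals are bounded uniformly in $\Im b_j$, so all the errors are of the size stated in \eqref{tube2}.
\end{proof}

\subsection{Continuation in the spectral variables}
It will suffice to prove Theorem~\ref{main} on a small open set of parameters. We call periods with $\Re\o_i>0$ \emph{separated} if
\begin{equation}\label{sep}
\frac{\o_1}{\o_2}\notin\R,\qquad \Re(\o_1\o_2)>0,\qquad \Re\o_2>2n^3\Re\o_1,\qquad \Re\hat\o_2>2n^3\Re\hat\o_1 .
\end{equation}
Such periods form a non-empty open set. Put
\begin{equation*}
\alpha=\Re\o_1,\qquad \beta=\Re\hat\o_1 .
\end{equation*}
Let $\D$ be an open disc centred at $\o_2$ on which $|g-\o_2|<\delta(\bo)/2$ and $|\hat g-\hat\o_2|<\delta(\hat\bo)/2$. Every $g$ in the closure of $\D$ is admissible and satisfies $\Re g>n^3\alpha$ and $\Re\hat g>n^3\beta$. Moreover, $g\notin\cL$ unless $g=\o_2$. Lemma~\ref{expb} applies to the couplings $g$, $g^*$ and to their duals.

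\begin{prop}\label{cont}
Let the periods be separated and $\bx\in\cC$.

{\rm(i)} The function $\psi/\hat\Pi$ extends holomorphically to $(\bb,g)\in\C^n\times\D$. For $g\ne\o_2$ we have $\psi(\,\cdot\,,\bx)\in\hat\cQ$.

{\rm(ii)} For $\bb\in\hat\Omega$,
\begin{equation}\label{crude}
|\psi(\bb,\bx)|\le e^{C(1+|\bb|)}(1+|\bx|)^Ne^{2\pi h(\bv,\bx)} .
\end{equation}

{\rm(iii)} Put $\varphi(\bb,\bx)=e^{-2\pi(\bb,\bx)}\psi(\bb,\bx)\prod_{i<j}\hat m(b_{ij})$. For $\bb\in\hat\Omega$ with $d(\bv)\ge\beta$,
\begin{equation}\label{sharp}
|\varphi(\bb,\bx)-1|\le e^{C_1(1+|\bb|)}(1+|\bx|)^Ne^{-c_1d(\bx)} .
\end{equation}
The constants $C,N,C_1,c_1$ are positive and depend only on $n$ and $\bo$.
\end{prop}
\begin{proof}
Since $\Re\hat g^*<\Re\hat\o_2$, formulas \eqref{eig} and \eqref{dual} give $\hat M_r\psi=e_r(e^{2\pi\hat\o_1\bx})\psi$ in the variable $\bb$. With $\bb^-=\bb-\hat\o_1\be_{[r]}$ we write this as
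\begin{equation}\label{rec}
\hat A_{[r]}(\bb^-)\,\psi(\bb)=e_r\bigl(e^{2\pi\hat\o_1\bx}\bigr)\psi(\bb^-)-\sum_{|I|=r,\ I\ne[r]}\hat A_I(\bb^-)\,\psi(\bb^-+\hat\o_1\be_I).
\end{equation}
We apply this formula when
\begin{equation}\label{gap}
\bv\in\cC,\qquad v_r-v_{r+1}>2\beta .
\end{equation}
By Lemma~\ref{hlem}, the real part $\bu$ of each argument on the right then satisfies $\langle\bu\rangle\le\langle\bv\rangle-\beta$. If $\bv\in\cC$ and \eqref{gap} fails for all $r$, then $\langle\bv\rangle<n^3\beta/3$, and Lemma~\ref{tube} applies directly.

(i) The function $f=\psi/\hat\Pi$ is symmetric and holomorphic in the tube $\langle\bv\rangle<n^3\beta$. Suppose that it extends to a tube $\langle\bv\rangle<\rho$ with $\rho\ge n^3\beta$, meromorphically in $(\bb,g)$, with poles only on hyperplanes $b_{ij}\in\hat\cL$. The difference equations persist, because each of them is defined on a convex tube.

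After a permutation, every boundary point $\bv$ satisfies \eqref{gap} for some $r$. Rewrite \eqref{rec} by means of \eqref{gauge} and solve for $f(\bb)$. This extends $f$ to the tube over the ball of radius $\beta/n^2$ about $\bv$. The new poles are again on lattice hyperplanes, because $1/\hat B(z)$ is holomorphic for $\Re z>0$.

If two of these balls meet, then their intersection meets the convex set $\langle\bv\rangle<\rho$. The extensions therefore agree. This increases $\rho$ by a fixed amount, so $f$ extends meromorphically to $\C^n\times\D$.

We now show that there are no poles. By symmetry it is enough to consider a hyperplane $b_{12}=z$ with $z\in\hat\cL$ and $\Re z\ge0$. If $\Re z\le2\beta$, it meets the initial tube and is not polar. If $\Re z>2\beta$, use the equation with $r=1$ at a generic point of the hyperplane. It expresses $f$ through its values near generic points of the hyperplanes $b_{12}=z-\hat\o_1$ and $b_{12}=z-2\hat\o_1$. The coefficients are regular, since $1/\hat B(u)$ and $\hat B(-u)/\hat B(u)$ are holomorphic for $\Re u>0$. Induction on the integer part of $\Re z/\beta$ shows that $f$ is holomorphic. Quasi-invariance follows from Lemma~\ref{Qlem}(ii).

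(ii) On $\hat\Omega$ all $\hat A_I^{\pm1}$ are bounded, by Lemma~\ref{expb}. Also
\begin{equation}\label{er}
e_r\bigl(e^{2\pi\hat\o_1\bx}\bigr)=e^{2\pi\hat\o_1(\be_{[r]},\bx)}\bigl(1+O(e^{-2\pi\beta d(\bx)})\bigr),\qquad\bx\in\cC .
\end{equation}
Suppose that \eqref{tube1} holds with some constant at the points on the right of \eqref{rec}. By \eqref{er} and Lemma~\ref{hlem} it then holds at $\bb$, with this constant multiplied by a fixed factor. After at most $\langle\bv\rangle/\beta$ steps we reach the range of Lemma~\ref{tube}. This gives \eqref{crude}.

(iii) Assume \eqref{gap} and multiply \eqref{rec} by $e^{-2\pi(\bb,\bx)}\prod_{i<j}\hat m(b^-_{ij})$. Since $\hat m(z+\hat\o_1)=\hat A(z)\hat m(z)$, the left-hand side becomes $\varphi(\bb,\bx)$. Estimate the right-hand side by \eqref{er}, \eqref{crude} and Lemmas \ref{expb} and \ref{hlem}. We obtain
\begin{equation*}
|\varphi(\bb,\bx)-\varphi(\bb^-,\bx)|\le e^{C(1+|\bb|)}(1+|\bx|)^Ne^{-2\pi\beta d(\bx)} .
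\end{equation*}
In $O(1+|\bb|)$ such steps all the differences $v_r-v_{r+1}$ are brought into $[\beta,2\beta]$. There we use \eqref{tube2}, together with the bound on $\hat m$ from Lemma~\ref{expb}.
\end{proof}

\section{Modular transformation}\label{sec:mod}
\subsection{Difference of the two sides}
Put $t=-\imath\hat\tau$ and $\tilde q=e^{-2\pi\imath/\tau}$. Under the assumptions of Theorem~\ref{main} we have $\Re t>0$, and
\begin{equation*}
F(\ba|\tau)=e^{\pi t\ba^2}W(\ba)H(\ba|q),\qquad \hat F(\bb|-1/\tau)=e^{\pi\bb^2/t}\,\hat W(\bb)\hat H(\bb|\tilde q).
\end{equation*}
The left-hand side of \eqref{S} equals
\begin{equation}\label{J}
J(\bb)=\int_\cC d\bx\;e^{-\pi t\bx^2}\,\Theta(\bx)\,\psi(\bb,\bx),
\end{equation}
where, by \eqref{WV},
\begin{equation*}
\Theta(\bx)=H(\imath\bx|q)\prod_{i<j}V(\imath x_{ij})\,m(-\imath x_{ij})\,e^{-\pi\hat gx_{ij}} .
\end{equation*}
Proposition~\ref{conv} and the asymptotics \eqref{mas}, \eqref{Vas} give $|\Theta(\bx)|\le C(1+|\bx|)^N$. By Lemma~\ref{tube}, the integral converges absolutely and is holomorphic in all variables in the range of Theorem~\ref{main}. For non-real $\o_1/\o_2$ the same asymptotics and \eqref{Hlim} give
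\begin{equation}\label{Theta}
\Theta(\bx)=(1+o(1))\prod_{i<j}x_{ij}^\kappa,\qquad d(\bx)\to\infty .
\end{equation}
We have to prove that the symmetric function
\begin{equation}\label{D}
D(\bb)=\frac{e^{-\pi\bb^2/t}J(\bb)}{\hat W(\bb)}-t^{-w}\hat H(\bb|\tilde q)
\end{equation}
vanishes.

\begin{lemma}\label{entire}
Let the periods be separated. Then $D/\hat\Pi_0$ extends holomorphically to $(\bb,g)\in\C^n\times\D$. If $D\not\equiv0$, then the first non-zero coefficient $G(\bb)$ of its expansion in powers of $g-\o_2$ is entire.
\end{lemma}
\begin{proof}
Write $D=e^{-\pi\bb^2/t}\,\hat\Pi_0f$, where $f=\bigl(J-t^{-w}\hat F(\,\cdot\,|-1/\tau)\bigr)/\hat\Pi$. By \eqref{crude} and Lemma~\ref{disc}, $|\psi/\hat\Pi|\le e^{C(1+|\bx|)}$ locally uniformly on $\C^n\times\D$. Hence \eqref{J} continues $J/\hat\Pi$ to this domain. By Propositions \ref{FQ} and \ref{cont}(i), $f$ is holomorphic there and satisfies
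\begin{equation*}
f(\bb)=\hat P_{p,s}(\bb;\hat g^*)\,f(\hat\sigma_s\bb),\qquad\bb\in\hat\cH_{p,s},\quad p,s\ge1 .
\end{equation*}
The factor with $(i,j)=(-1,0)$ in \eqref{P} shows that $\hat P_{p,s}(\bb;\hat g^*)$ is divisible by $\hat g^*-\hat\o_1=\hat\o_2-\hat g$. So the first non-zero Taylor coefficient of $f$ at $g=\o_2$ vanishes on these hyperplanes and on their images under permutations. These are exactly the poles of $\hat\Pi_0$. They are simple, and $\hat\Pi_0$ does not depend on $g$.
\end{proof}

\subsection{Three estimates}
Let $X=\{\bxi\in\R^n\colon|\bxi|<n^2d(\bxi)\}$. This is a non-empty open cone in $\cC$.

\begin{prop}\label{three}
Let the periods be separated and $\bxi\in X$. The following statements hold uniformly in $g\in\D\setminus\{\o_2\}$. The constants $C$ may depend on $t$ and $\bxi$.

{\rm(i)} If $t>0$, then $|D(\bb)|\le\exp\bigl(\pi|\Im\bb|^2/t+C(1+|\bb|)\bigr)$ for $\bb\in\hat\Omega$.

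{\rm(ii)} If $t>0$, then $|D(\pm\imath R\bxi)|\le e^{CR}$ for large $R>0$.

{\rm(iii)} There is $t_0(\bo)>0$, independent of $\bxi$, with the following property. If $\tau$ is as in Theorem~\ref{main} and $|t|<t_0(\bo)$, then $D(\bb)\to0$ when $\bb\in\hat\Omega$, $\bb=\pm tR\bxi+O(1)$ and $R\to+\infty$.
\end{prop}
\begin{proof}
The function $D$ is symmetric, and $X$ is invariant under $\bxi\to(-\xi_n,\dots,-\xi_1)$. So in (ii) and (iii) it suffices to treat one sign.

(i) Substituting \eqref{crude} into \eqref{J} gives $|J(\bb)|\le\exp\bigl(\pi|\Re\bb|^2/t+C(1+|\bb|)\bigr)$. Now use Lemma~\ref{expb} for $\hat W^{-1}$ and \eqref{Hlim} for $\hat H$.

(ii) The definitions give $\mu(\bx;g^*)=\eta^{-2}(\bx)\mu(\bx;g)$ and $W(\imath\bx;g^*)=\eta(\bx)W(\imath\bx;g)$, while $H$ is invariant under $g\to g^*$. By the reflection symmetry \eqref{refl}, for real $\bl$ the value $D(\imath\bl)$ is invariant too. In this part of the proof we may therefore assume that $g^*\in\D\setminus\{\o_2\}$. Then $\Re g<\Re\o_2$, so \eqref{eig} holds, and $\Re g^*>8\alpha$.

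Fix a real $\bl$. By \eqref{dual} and Lemma~\ref{tube}, $\Psi_\bl(-\imath\ba)$ is holomorphic and bounded in the tube $\mathcal T=\{\max|\Re a_j|\le\alpha\}$. For imaginary $\ba$ it is at most $C(1+|\bl|)^N$. For a function $\Phi$ holomorphic on $\mathcal T$ with Gaussian decay there, put
\begin{equation*}
[\Phi]=\frac1{n!}\int_{\R^n}d\bx\;\mu(\bx)\Psi_\bl(\bx)\Phi(\imath\bx).
\end{equation*}
We claim that
\begin{equation}\label{inttw}
[M_r\Phi]=e_r\bigl(e^{-2\pi\o_1\bl}\bigr)\,[\Phi];
\end{equation}
compare \cite{BK}. Indeed, $\mu A_I$ is obtained from $\mu$ by replacing $m(a_{ij})$ with $m(a_{ij}+\o_1)$ for $i\in I$, $j\notin I$. In the $I$-th term shift the contour by $-\o_1\be_I$. The arguments of $m$ stay in the strip $0\le\Re z\le\alpha$, where $m$ is holomorphic and exponentially bounded. The integrand becomes $\mu(\bx)A_I(-\ba)\Psi_\bl(-\imath(\ba-\o_1\be_I))\Phi(\ba)$ with $\ba=\imath\bx$. Sum over $I$ and apply \eqref{eig} to $\Psi_{-\bl}$ at the point $-\ba$. This proves \eqref{inttw}.

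For $\bk\in\Z^n\cap\cC$ put
\begin{equation*}
M^\bk=M_1^{k_1-k_2}\cdots M_{n-1}^{k_{n-1}-k_n}M_n^{k_n}.
\end{equation*}
This operator contains only shifts by $\o_1\bu$ with $\bu\in\Z^n$ and $|\bu|\le|\bk|$, because $(\be_I,\be_{I'})\le\min(|I|,|I'|)$. On $\Omega$ the coefficients $A_I$ are bounded, and $|F(\ba|\tau)|\le|e^{\pi t\ba^2}|e^{C(1+|\ba|)}$ by Lemma~\ref{expb} and \eqref{Hlim}. Hence for $\ba\in\Omega$ with $\max|\Re a_j|\le2\alpha$,
\begin{equation}\label{MkF}
|M^\bk F(\ba)|\le e^{\pi t\alpha^2|\bk|^2+C(1+|\bk|)}\sum_{|\bu|\le|\bk|}e^{-c\,|\Im\ba+\bu\Im\o_1|^2}.
\end{equation}

By Proposition~\ref{FQ} and Lemma~\ref{Qlem}(i) we have $M^\bk F\in\cQ$. In particular, $M^\bk F$ is holomorphic for $\max|\Re a_{ij}|<\Re g^*$. Lemma~\ref{disc} therefore extends \eqref{MkF}, with new constants independent of $\bk$, to the whole tube $\mathcal T$. Thus \eqref{inttw} can be applied repeatedly, and
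\begin{equation*}
\bigl|[M^\bk F]\bigr|\le(1+|\bl|)^Ne^{\pi t\alpha^2|\bk|^2+C(1+|\bk|)} .
\end{equation*}

Take $\bl=-R\bxi$. For large $R$ we have $|e_r(e^{2\pi\o_1R\bxi})|\ge\frac12e^{2\pi\alpha R(\be_{[r]},\bxi)}$, and for $r=n$ the modulus equals the exponential exactly. Since $[F]=J(-\imath R\bxi)$, we get
\begin{equation*}
|J(-\imath R\bxi)|\le\exp\bigl(\pi t\alpha^2|\bk|^2-2\pi\alpha R(\bk,\bxi)+C(R+|\bk|)\bigr).
\end{equation*}
The choice $k_j=\lfloor R\xi_j/(t\alpha)\rfloor$ gives $|J(-\imath R\bxi)|\le e^{-\pi R^2\bxi^2/t+CR}$. This cancels the Gaussian in \eqref{D}. On $\imath\R^n$ the function $\hat W^{-1}$ is exponentially bounded and $\hat H$ is bounded, so (ii) follows.

(iii) By \eqref{J} and \eqref{WV}, the first term of \eqref{D} equals
\begin{equation}\label{saddle}
\prod_{i<j}\hat V(b_{ij})^{-1}\int_\cC d\bx\;e^{-\pi t(\bx-\bb/t)^2}\,\Theta(\bx)\,\varphi(\bb,\bx).
\end{equation}
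Let $\bb=t(R\bxi+\bm\zeta)$ with bounded $\bm\zeta\in\C^n$. For large $R$ we have $d(\Re\bb)\ge\beta$, and $\hat V(b_{ij})=(1+o(1))(tR\xi_{ij})^\kappa$ by \eqref{Vas}. Put $\bx=R\bxi+\by$, so that $d(\bx)\ge R\,d(\bxi)-2|\by|$. Then \eqref{sharp} gives
\begin{equation*}
|\varphi(\bb,\bx)-1|\le CR^Ne^{C|\by|}\exp\bigl(-R\,(c_1d(\bxi)-C_1|t||\bxi|)\bigr).
\end{equation*}
Set $t_0=c_1/(n^2C_1)$. For $|t|<t_0$ the error made by replacing $\varphi$ with $1$ in \eqref{saddle} is exponentially small in $R$. So is the contribution of the region $|\by|>R\,d(\bxi)/4$.

In the remaining region $\Theta(R\bxi+\by)/\prod_{i<j}(R\xi_{ij})^\kappa$ is bounded and tends to $1$ pointwise, by \eqref{Theta}. By dominated convergence, \eqref{saddle} tends to
\begin{equation*}
t^{-\kappa n(n-1)/2}\int_{\R^n}d\by\;e^{-\pi t(\by-\bm\zeta)^2}=t^{-w},
\end{equation*}
uniformly in $\bm\zeta$ and $g$. By \eqref{Hlim}, $t^{-w}\hat H(\bb|\tilde q)$ has the same limit.
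\end{proof}

\subsection{Transformation of the Nekrasov function}
\Main*
\begin{proof}
Absolute convergence was shown after \eqref{J}. Fix separated periods.

\emph{Scaling.} Let $\gamma>0$. The functions $\mu$, $\Psi$ and $H$ do not change under
\begin{equation*}
(\bx,\bl,g,\bo,\tau)\to(\gamma\bx,\ \bl/\gamma,\ \gamma g,\ \gamma\bo,\ \tau).
\end{equation*}
The parameter $t$ becomes $t/\gamma^2$. By \eqref{WV} and \eqref{Vint}, $W$ and $\hat W$ are multiplied by $\gamma^{\kappa n(n-1)/2}$ and by its inverse, respectively. Hence
\begin{equation}\label{scale}
D(\bb/\gamma;\gamma g|\gamma\bo)=\gamma^{2w}D(\bb;g|\bo).
\end{equation}
Choose a closed disc about $\gamma=1$ on which $\gamma\bo$ is separated and $|\arg\gamma|<\pi/4$. For any $t>0$, small $\bb$ and $g$ close to $\o_2$, both sides of \eqref{scale} are holomorphic in $\gamma$ on this disc. So \eqref{scale} holds on the disc, and by continuation it holds for all $\bb$.

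Fix a non-real $\gamma$ in the disc. Then take any $t>0$ with $t<t_0(\bo)$ and $|t/\gamma^2|<t_0(\gamma\bo)$. The corresponding $\tau=\imath t\o_1\o_2$ lies in the upper half-plane by \eqref{sep}.

\emph{Vanishing.} Suppose that $D\not\equiv0$ on $\C^n\times\D$, and let $G$ be the entire function of Lemma~\ref{entire}. Cauchy's formula on a small circle about $g=\o_2$ transfers the three estimates of Proposition~\ref{three} to $G$. Since $G$ is entire, Lemma~\ref{disc} removes the restriction $\bb\in\hat\Omega$ from them. Thus for $\bxi\in X$ the entire function $\phi(z)=G(z\bxi)$ has the following properties:
\begin{gather*}
|\phi(z)|\le e^{C(\Im z)^2+C(1+|z|)}\ \text{ on }\C,\qquad |\phi(z)|\le e^{C(1+|z|)}\ \text{ on }\imath\R,\\
\phi(z)\to0\ \text{ as }z\to\pm\infty .
\end{gather*}
By \eqref{scale}, the first non-zero coefficient for the periods $\gamma\bo$ is a constant multiple of $G(\gamma\bb)$. Apply Proposition~\ref{three}(iii) to these periods in the same way. It shows that $\phi$ also tends to zero at both ends of the line $\gamma^{-1}\R$.

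By Lemma~\ref{hardy}, $\phi=0$. So $G$ vanishes on the open set $X\subset\R^n$, and hence identically. This contradiction shows that $D\equiv0$.

\emph{Continuation.} We have proved \eqref{S} for separated periods, $g\in\D$ and all small $t>0$. For real $\bl$ both sides are holomorphic in $(\bo,g,\tau)$ on the open set described in the theorem. For each $\bo$ with $\Re\o_i>0$, the allowed pairs $(g,\tau)$ form a convex set, which contains $(Q/2,\ \imath\sqrt{\o_1\o_2})$. So the whole parameter set is connected. The identity extends first to all $(g,\tau)$ for separated periods, and then to all periods. Finally, both sides are holomorphic in $\bl$ in the stated tube.
\end{proof}

\subsection{Partition function on the four-sphere}
\Sphere*
\begin{proof}
For $\tau,\tau'$ in the upper half-plane put
\begin{equation*}
I(\tau,\tau')=\frac1{n!}\int_{\R^n}d\bx\;\mu(\bx)\,F(\imath\bx|\tau)\,F(-\imath\bx|\tau').
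\end{equation*}
Expressing $S_2$ through $\Gamma_2$, we find
\begin{equation*}
\mu(\bx)\,W(\imath\bx)^2=\prod_{i\ne j}\frac{\Upsilon(\imath x_{ij})}{\Upsilon(g+\imath x_{ij})}.
\end{equation*}
This product and the function $H$ are invariant under $g\to g^*$. Since $\o_1\o_2=1$, it follows that $\hat I=I$.

In $\hat I(-1/\tau,-1/\tau')$ express the factor $\hat F(\imath\bl|-1/\tau)$ by \eqref{S}. The resulting double integral converges absolutely by \eqref{tube1}. Change $\bl$ to $-\bl$ and use $\Psi_{-\bl}(\bx)=\hat\Psi_{-\bx}(\bl)$. The integral over $\bl$ is then given by Theorem~\ref{main} for the dual parameters:
\begin{equation*}
\frac1{n!}\int_{\R^n}d\bl\;\hat\mu(\bl)\,\hat\Psi_{-\bx}(\bl)\,\hat F(\imath\bl|-1/\tau')=(-\imath\tau')^wF(-\imath\bx|\tau').
\end{equation*}
Therefore
\begin{equation*}
I(-1/\tau,-1/\tau')=(-\imath\tau)^w(-\imath\tau')^w\,I(\tau,\tau').
\end{equation*}
For $\tau'=-\bar\tau$ the factor on the right is $|\tau|^{2w}$. So $(\Im\tau)^wI(\tau,-\bar\tau)$ is invariant under $\tau\to-1/\tau$. Its invariance under $\tau\to\tau+1$ is immediate from \eqref{F}.

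Integration over the centre of mass shows that $I(\tau,-\bar\tau)$ is a constant multiple of $(\Im\tau)^{-1/2}\mathcal Z(\tau)$. It remains to note that $w-\frac12=\frac12(n-1)(1+n\kappa)$.
\end{proof}

\section*{Appendix}
\appendix
\section{The double gamma and double sine functions}\label{AppA}
Let $\Re\o_i>0$. The double gamma function \cite{B} is $\Gamma_2(z)=\exp\partial_u\zeta_2(u,z)|_{u=0}$, where $\zeta_2(u,z)$ is the continuation of $\sum_{p,s\ge0}(z+p\o_1+s\o_2)^{-u}$. The function $1/\Gamma_2$ is entire. Its zeros are the points $-p\o_1-s\o_2$ with $p,s\ge0$, and they are simple if $\o_1/\o_2\notin\R$. The double sine function is $S_2(z)=\Gamma_2(Q-z)/\Gamma_2(z)$. It does not change when $z$ and $\bo$ are multiplied by the same positive number. We have
\begin{equation}\label{G1}
\begin{gathered}
\Gamma_1(z):=\frac{\Gamma_2(z)}{\Gamma_2(z+\o_1)}=\frac{\o_2^{z/\o_2-1/2}}{\sqrt{2\pi}}\,\Gamma\Bigl(\frac z{\o_2}\Bigr),\\
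\frac{S_2(z)}{S_2(z+\o_1)}=\frac1{\Gamma_1(z)\Gamma_1(\o_2-z)}=2\sin\frac{\pi z}{\o_2}.
\end{gathered}
\end{equation}
Consequently $m(z+\o_1)=A(z)m(z)$, and for $p,s\ge1$
\begin{equation}\label{rect}
\frac{\Gamma_2(z+p\o_1)\,\Gamma_2(z+s\o_2)}{\Gamma_2(z)\,\Gamma_2(z+p\o_1+s\o_2)}=\prod_{i=0}^{p-1}\prod_{j=0}^{s-1}(z+i\o_1+j\o_2).
\end{equation}

In the rest of this appendix the parameters are admissible, and all estimates are locally uniform in them. The function $m$ is holomorphic for $-\Re g<\Re z<\Re Q$. The asymptotics of the double sine function (\cite{R2}, and \cite[Section 2]{Ra} for complex periods) give, uniformly in vertical strips,
\begin{equation}\label{mas}
m(z)=e^{\mp\imath\pi\hat g(z-g^*/2)}\bigl(1+O(e^{-c|\Im z|})\bigr),\qquad\Im z\to\pm\infty .
\end{equation}
The Fourier transform of $K$, see \cite[Appendix A]{BDKK4}, can be written as
\begin{equation}\label{four}
\int_\R du\;K(u)\,e^{(2\pi z-\pi\hat g)u}=\frac{c_0}{\hat m(z)},\qquad0<\Re z<\Re\hat g .
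\end{equation}

The one-loop factor is $W(\ba)=\prod_{i<j}W(a_{ij})$, where the even function $W(z)$ is
\begin{equation}\label{WV}
W(z)=\frac{\Gamma_2(g^*+z)\Gamma_2(g^*-z)}{\Gamma_2(Q+z)\Gamma_2(Q-z)}=\frac{V(z)}{m(z)},\qquad
V(z)=\frac{\Gamma_2(z+g)\Gamma_2(z+g^*)}{\Gamma_2(z)\Gamma_2(z+Q)} .
\end{equation}
For $\Re z>0$ the Mellin representation of $\zeta_2$ gives
\begin{equation}\label{Vint}
\log V(z)=\kappa\log z-\int_0^\infty\frac{du}u\,e^{-zu}\biggl(\frac{(1-e^{-gu})(1-e^{-g^*u})}{(1-e^{-\o_1u})(1-e^{-\o_2u})}-\kappa\biggr).
\end{equation}
The coefficient of $e^{-zu}$ in the integrand is smooth on $[0,\infty)$, tends to zero and has an integrable derivative. Integration by parts yields
\begin{equation}\label{Vas}
V(z)=z^\kappa\bigl(1+O(z^{-1})\bigr),\qquad z\to\infty,\quad\Re z\ge0 .
\end{equation}

\begin{lemma}\label{expb}
Let $\o_1/\o_2\notin\R$ and $\dist(g,\cL)\le\delta/2$. For $\dist(z,\cL)\ge\delta$ we have
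\begin{equation*}
|A(z)|^{\pm1}\le C,\qquad|m(z)|^{\pm1}\le e^{C(1+|z|)},\qquad|W(z)|^{\pm1}\le e^{C(1+|z|)} .
\end{equation*}
The last bound also holds for $z\in\imath\R$.
\end{lemma}
\begin{proof}
All zeros and poles of $A$, $m$, $V$ and $W$ lie within distance $\delta/2$ of $\cL$. The function $A$ is $\o_2$-periodic and has non-zero limits as $\Im(z/\o_2)\to\pm\infty$. This gives the first bound. For the second, move $z$ into the strip $0\le\Re z\le\Re\o_1$ by $O(1+|z|)$ shifts by $\pm\o_1$, and use \eqref{mas}. For the third we may assume $\Re z\ge0$ and use \eqref{WV} and \eqref{Vas}. On $\imath\R$ the function $W$ has no zeros or poles, and \eqref{mas}, \eqref{Vas} apply directly.
\end{proof}

\section{Some inequalities}\label{AppB}
\begin{lemma}\label{inter}
Let $x_1\ge\dots\ge x_n$ and $y_1\ge\dots\ge y_{n-1}$. Let $y_j^*$ be the point of $[x_{j+1},x_j]$ nearest to $y_j$. Then
\begin{equation*}
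L(\bx,\by)=\langle\bx\rangle+\langle\by\rangle-\sum_{i,j}|x_i-y_j|\le-2\sum_j|y_j-y_j^*|,
\end{equation*}
with equality if $|y_j-x_j|\le d(\bx)/4$ for all $j$. Moreover, $h(\bv',\by^*)\le h(\bv,\bx)$ for $\bv=(\bv',0)$.
\end{lemma}
\begin{proof}
Put $\nu(u)=\#\{i\colon x_i>u\}-\#\{j\colon y_j>u\}$. Write each distance in $L$ as the integral of the indicator of an interval. This gives $L=-\int_\R\nu(\nu-1)\,du$. For almost every $u$, the number of $j$ such that $u$ lies between $y_j$ and $y_j^*$ is $(-\nu)^++(\nu-1)^+$. For integer $\nu$ this number is at most $\nu(\nu-1)/2$, with equality when $|\nu|\le1$. The first two assertions follow.

By interlacing, the sum of any $k$ components of $(\by^*,\ \underline\bx-\underline\by^*)$ is at most $x_1+\dots+x_k$, with equality for $k=n$. So this vector lies in the convex hull of $S_n\bx$, which gives the last assertion.
\end{proof}

\begin{lemma}\label{hlem}
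Let $\bv,\bx\in\cC$ and $v_r-v_{r+1}\ge2\beta>0$. Put $\bv^-=\bv-\beta\be_{[r]}$. If $|I|=r$ and $I\ne[r]$, then
\begin{equation*}
h(\bv^-+\beta\be_I,\bx)\le(\bv,\bx)-\beta(x_r-x_{r+1}).
\end{equation*}
Moreover, $\langle\bv^-+\beta\be_I\rangle\le\langle\bv\rangle-2\beta$ and $\langle\bv^-\rangle=\langle\bv\rangle-r(n-r)\beta$.
\end{lemma}
\begin{proof}
Let $\Sigma_k(\bu)$ be the sum of the $k$ largest components of $\bu$. Then
\begin{equation*}
h(\bu,\bx)=\sum_{k<n}(x_k-x_{k+1})\Sigma_k(\bu)+x_n\underline\bu .
\end{equation*}
For $\bu=\bv^-+\beta\be_I$ we have $\Sigma_k(\bu)\le\Sigma_k(\bv^-)+\beta\min(k,r)=\Sigma_k(\bv)$. For $k=r$ this bound improves by $\beta$. Indeed, let $|I'|=r$. If $I'=[r]$, then $(\be_I,\be_{I'})\le r-1$. Otherwise $(\bv^-,\be_{I'})\le\Sigma_r(\bv^-)-\beta$. This proves the first inequality. The second is its special case $\bx=(n-1,n-3,\dots,1-n)$, and the last identity is immediate.
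\end{proof}

The first half of the next proof is the classical argument for Hardy's theorem \cite{H}.

\begin{lemma}\label{hardy}
Let $\phi$ be entire, with $|\phi(z)|\le e^{C(\Im z)^2+C(1+|z|)}$ on $\C$ and $|\phi(z)|\le e^{C(1+|z|)}$ on $\imath\R$. If $\phi$ tends to zero at both ends of two distinct lines through the origin, then $\phi=0$.
\end{lemma}
\begin{proof}
In the quadrant $z=u+\imath v$, $u,v\ge0$, put $\phi_1(z)=\phi(z)e^{-C-C(1-\imath)z}$. Then $|\phi_1|\le e^{Cv^2}$ in the quadrant, and $|\phi_1|\le1$ for $u=0$. For $\ve>0$ the function $\phi_1(z)e^{\imath\ve z^2}$ is bounded by $1$ on the rays $u=0$ and $Cv=2\ve u$. It has order at most $2$, and the angle between these rays is less than $\pi/2$. By the Phragm\'en--Lindel\"of principle it is bounded by $1$ between them. Letting $\ve\to0$, we get $|\phi_1|\le1$ in the quadrant. The other quadrants are treated in the same way, so $\phi$ is of exponential type.

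The two given lines cut the plane into four angles smaller than $\pi$, and $\phi$ is bounded on their sides. By the same principle $\phi$ is bounded. Hence it is constant, and the constant is zero.
\end{proof}

\begin{thebibliography}{BGKRX}
\bibitem[AGT]{AGT} L. F. Alday, D. Gaiotto, Y. Tachikawa, \textit{Liouville correlation functions from four-dimensional gauge theories}, Lett. Math. Phys. \textbf{91}, 167--197 (2010).
\bibitem[B]{B} E. W. Barnes, \textit{The theory of the double gamma function}, Phil. Trans. Roy. Soc. London A \textbf{196}, 265--387 (1901).
\bibitem[BDKK2]{BDKK2} N. Belousov, S. Derkachov, S. Kharchev, S. Khoroshkin, \textit{Baxter operators in Ruijsenaars hyperbolic system II. Bispectral wave functions}, Ann. Henri Poincar\'e \textbf{25}, 3259--3296 (2024).
\bibitem[BDKK3]{BDKK3} N. Belousov, S. Derkachov, S. Kharchev, S. Khoroshkin, \textit{Baxter operators in Ruijsenaars hyperbolic system III. Orthogonality and completeness of wave functions}, Ann. Henri Poincar\'e \textbf{25}, 3297--3332 (2024).
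\bibitem[BDKK4]{BDKK4} N. Belousov, S. Derkachov, S. Kharchev, S. Khoroshkin, \textit{Baxter operators in Ruijsenaars hyperbolic system IV. Coupling constant reflection symmetry}, Commun. Math. Phys. \textbf{405} (2024), arXiv:2308.07619.
\bibitem[BFFLM]{BFFLM} M. Bill\'o, M. Frau, F. Fucito, A. Lerda, J. F. Morales, \textit{S-duality and the prepotential of $\mathcal N=2^*$ theories (I): the ADE algebras}, JHEP \textbf{11}, 024 (2015).
\bibitem[BFHR]{BFHR} M. Bullimore, M. Fluder, L. Hollands, P. Richmond, \textit{The superconformal index and an elliptic algebra of surface defects}, arXiv:1401.3379 (2014).
\bibitem[BGKRX]{BGKRX} G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, Y. Xie, \textit{Virasoro conformal blocks and modular functor from Liouville CFT}, arXiv:2610.03540 (2026).
\bibitem[BK]{BK} N. Belousov, S. Khoroshkin, \textit{Ruijsenaars spectral transform}, arXiv:2411.19659 (2024).
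\bibitem[BKK]{BKK} M. Bullimore, H.-C. Kim, P. Koroteev, \textit{Defects and quantum Seiberg--Witten geometry}, JHEP \textbf{05}, 095 (2015).
\bibitem[C]{C} O. Chalykh, \textit{Macdonald polynomials and algebraic integrability}, Adv. Math. \textbf{166}, 193--259 (2002).
\bibitem[CE]{CE} O. Chalykh, P. Etingof, \textit{Orthogonality relations and Cherednik identities for multivariable Baker--Akhiezer functions}, Adv. Math. \textbf{238}, 246--289 (2013).
\bibitem[CO]{CO} E. Carlsson, A. Okounkov, \textit{Exts and vertex operators}, Duke Math. J. \textbf{161}, 1797--1815 (2012).
\bibitem[DDG]{DDG} F. Del Monte, H. Desiraju, P. Gavrylenko, \textit{Modular transformations of tau functions and conformal blocks on the torus}, arXiv:2508.14030 (2025).
\bibitem[DGG]{DGG} N. Drukker, D. Gaiotto, J. Gomis, \textit{The virtue of defects in 4D gauge theories and 2D CFTs}, JHEP \textbf{06}, 025 (2011).
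\bibitem[H]{H} G. H. Hardy, \textit{A theorem concerning Fourier transforms}, J. London Math. Soc. \textbf{8}, 227--231 (1933).
\bibitem[HH]{HH} N. Hama, K. Hosomichi, \textit{Seiberg--Witten theories on ellipsoids}, JHEP \textbf{09}, 033 (2012).
\bibitem[HLP]{HLP} K. Hosomichi, S. Lee, J. Park, \textit{AGT on the S-duality wall}, arXiv:1009.0340 (2010).
\bibitem[HR1]{HR1} M. Halln\"as, S. Ruijsenaars, \textit{Joint eigenfunctions for the relativistic Calogero--Moser Hamiltonians of hyperbolic type. I. First steps}, Int. Math. Res. Not. \textbf{2014}:16, 4400--4456 (2014).
\bibitem[HR3]{HR3} M. Halln\"as, S. Ruijsenaars, \textit{Joint eigenfunctions for the relativistic Calogero--Moser Hamiltonians of hyperbolic type. III. Factorized asymptotics}, Int. Math. Res. Not. \textbf{2021}:6, 4679--4708 (2021).
\bibitem[LF]{LF} B. Le Floch, \textit{Convergence of Nekrasov instanton sum with adjoint matter}, arXiv:2602.19425 (2026).
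\bibitem[MO]{MO} C. Montonen, D. Olive, \textit{Magnetic monopoles as gauge particles?}, Phys. Lett. B \textbf{72}, 117--120 (1977).
\bibitem[N]{N} N. Nekrasov, \textit{Seiberg--Witten prepotential from instanton counting}, Adv. Theor. Math. Phys. \textbf{7}, 831--864 (2003).
\bibitem[Ne]{Ne} N. Nemkov, \textit{Analytic properties of the Virasoro modular kernel}, arXiv:1610.02000 (2016).
\bibitem[NY]{NY} H. Nakajima, K. Yoshioka, \textit{Instanton counting on blowup. I. 4-dimensional pure gauge theory}, Invent. Math. \textbf{162}, 313--355 (2005).
\bibitem[P]{P} V. Pestun, \textit{Localization of gauge theory on a four-sphere and supersymmetric Wilson loops}, Commun. Math. Phys. \textbf{313}, 71--129 (2012).
\bibitem[R1]{R1} S. N. M. Ruijsenaars, \textit{Complete integrability of relativistic Calogero--Moser systems and elliptic function identities}, Commun. Math. Phys. \textbf{110}, 191--213 (1987).
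\bibitem[R2]{R2} S. N. M. Ruijsenaars, \textit{First order analytic difference equations and integrable quantum systems}, J. Math. Phys. \textbf{38}, 1069--1146 (1997).
\bibitem[Ra]{Ra} E. M. Rains, \textit{Limits of elliptic hypergeometric integrals}, Ramanujan J. \textbf{18}, 257--306 (2009).
\bibitem[SB]{SB} E. Sysoeva, A. Bykov, \textit{Recurrence relation for instanton partition function in $SU(N)$ gauge theory}, JHEP \textbf{03}, 220 (2023), arXiv:2209.14949.
\bibitem[T]{T} J. Teschner, \textit{From Liouville theory to the quantum geometry of Riemann surfaces}, arXiv:hep-th/0308031 (2003).
\bibitem[W]{W} N. Wyllard, \textit{$A_{N-1}$ conformal Toda field theory correlation functions from conformal $\mathcal N=2$ $SU(N)$ quiver gauge theories}, JHEP \textbf{11}, 002 (2009).
\end{thebibliography}
\end{document}
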